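# Kostant's theorem for commuting pairs, and Weyl modules over the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the variety of pairs of commuting nilpotent matrices is Cohen–Macaulay, and we determine its ideal and the character of its coordinate ring. We also prove Haiman's conjecture that the isospectral commuting variety of $\mathfrak{gl}_k$ is Gorenstein. We apply these results to two conjectures of Feigin and Loktev on Weyl modules over $\mathfrak{sl}_r[x,y]$. Both hold for all rectangular highest weights, and both fail in general.

## 1. Introduction

We work over $\mathbb C$. Let $U=\mathbb C^k$ and $G=GL(U)$, with diagonal and upper triangular subgroups $T\subset B$. Write $\mathfrak t\subset\mathfrak b\subset\mathfrak g$ for the Lie algebras and $\mathfrak n=[\mathfrak b,\mathfrak b]$. Put $\alpha_i=\epsilon_i-\epsilon_{i+1}$ and $Q_+=\sum\mathbb N\alpha_i$, where $0\in\mathbb N$.

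### Previous results

**Weyl modules.** Let $A=\mathbb C[x,y]$ and $V=\mathbb C^r$. Write a dominant weight of $\mathfrak{sl}(V)$ as $\lambda=\omega_{\mu_1}+\dots+\omega_{\mu_k}$, with $r>\mu_1\ge\dots\ge\mu_k>0$. The global Weyl module $\mathbb W(\lambda)$ is the universal integrable $\mathfrak{sl}(V)\otimes A$-module generated by a vector of weight $\lambda$ that is killed by the positive root currents. In the local Weyl module $W(\lambda)$, the Cartan currents vanishing at the origin also kill this vector.

Feigin and Loktev made two conjectures.

- **(G)** [FL1, Conjecture 1]. The natural map $\mathbb W(\lambda)\to\bigotimes_j(\wedge^{\mu_j}V\otimes A)$ is injective.
- **(L)** [FL2, Conjecture 1]. As an $\mathfrak{sl}(V)$-module, $W(\lambda)\cong\bigoplus_{a\in\mu+Q_+}\wedge^{a_1}V\otimes\dots\otimes\wedge^{a_k}V$.

They proved both for $\lambda=k\omega_1$, where (L) rests on Haiman's $(k+1)^{k-1}$ theorem [H3]. For general $\lambda$ they proved the lower bound in (L). I know of no later general result.

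**Commuting matrices.** Let $C\subset\mathfrak g^2$ be the scheme $[X,Y]=0$, and let $\mathcal N\subset C$ be the reduced variety of nilpotent pairs. Let $\mathfrak X\subset C\times\mathfrak t^2$ be the reduced variety of commuting pairs together with an ordering $(x_i,y_i)$ of their joint eigenvalues.

Baranovsky [Ba] proved that $\mathcal N$ is irreducible. Haiman conjectured that $\mathfrak X$ is Gorenstein [H1, §8]. His $n!$ theorem [H2] proves this over pairs having a cyclic vector. Ginzburg [Gi] proved that the *normalization* of $\mathfrak X$ is Gorenstein in every Lie type; for $\mathfrak{sp}_6$, the variety itself is not normal. Sempliner and Yang [SY] recently proved that $C$ is normal and Cohen–Macaulay. Ma [Ma] computed characters of the sheaves on $\mathcal N$ that come from cuspidal $D$-modules. These results do not determine $\mathbb C[\mathcal N]$.

### New results

The first theorem is the two-matrix analogue of Kostant's theorem on the nilpotent cone [Ko].

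**Theorem A.**

1. *The ideal of $\mathcal N$ is generated by the entries of $[X,Y]$ and the traces $\operatorname{tr}X^aY^b$, $a+b>0$. The variety $\mathcal N$ is Cohen–Macaulay.*
2. *For every finite-dimensional $G$-module $M$, with weight spaces $M(\beta)$,*
$$\dim(\mathbb C[\mathcal N]\otimes M)^G=\sum_{\beta\in Q_+}\dim M(\beta).$$
*The bigraded character of $\mathbb C[\mathcal N]$ is*
$$\sum_{w\in S_k}w\left(\frac{\prod_{j>i+1}(1-qt\,z_i/z_j)}{\prod_{i<j}(1-z_j/z_i)(1-q\,z_i/z_j)(1-t\,z_i/z_j)}\right).$$
3. *The variety $\mathfrak X$ is normal and Gorenstein.*

**Theorem B.** *For all $k\ge1$ and $0<m<r$, both (G) and (L) hold for $\lambda=k\omega_m$. Moreover*
$$W(k\omega_m)\cong\big(\mathbb C[\mathcal N]\otimes\wedge^{km}(V\otimes U)\big)^{SL(U)},$$
*so Theorem A gives its bigraded character. In particular,*
$$\sum_{k\ge0}\dim W(k\omega_m)\,z^k=\exp\sum_{j\ge1}\binom{rj}{mj}\frac{z^j}{j}.$$

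**Theorem C.** *Conjecture (L) fails for some $r$ and some $\lambda$ with $k=6$. Conjecture (G) fails for some $r$ and some $\lambda$ with $k=30$.*

Haiman's two theorems are special cases of Theorems A and B, and we use neither. The proof of Theorem C is asymptotic and does not exhibit an explicit $\lambda$.

The main tool is a vanishing theorem (Theorem 7). Its proof lifts to coherent sheaves the character computation by which Blasiak, Haiman, Morse, Pun and Seelinger proved their shuffle theorem [BHMPS]. Their nonsymmetric Hall–Littlewood polynomials become twisted forms of Bezrukavnikov's exotic sheaves [Be], and their Cauchy identity becomes a filtration.

Theorem A is trivial for $k=1$, so in proving it we assume $k\ge2$.

## 2. Exceptional collections

Let $\mathcal S=\mathcal S_k$ be the stack $\mathfrak n/B=T^*(G/B)/G$. A vector of $T$-weight $-\lambda$ is said to have *label* $\lambda$. Thus the coordinate $X_{ab}$ has label $\epsilon_a-\epsilon_b$. Let $L_\lambda$ be the line bundle of label $\lambda\in\mathbb Z^k$, and let $\mathcal C\subset D^b\mathrm{Coh}(\mathcal S)$ be the thick subcategory that these generate. "Filtered by" means "a finite iterated extension of".

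Cohomology on $\mathcal S$ is the $T$-invariant part of Chevalley–Eilenberg cohomology of $\mathfrak n$. Hence
$$\mathrm{RHom}(L_\mu,L_\lambda)=0\ \text{ unless }\ \mu-\lambda\in Q_+,\qquad \mathrm{REnd}(L_\lambda)=\mathbb C.\tag{1}$$
These complexes are finite-dimensional, with Euler characteristic $\delta_{\mu\lambda}$.

We use the affine braid group action of Bezrukavnikov and Riche [BR, Theorem 1.6.1]. Its generator $J_i$ is an autoequivalence of $D^b\mathrm{Coh}(\mathcal S)$ with two properties:

- it commutes with tensoring by representations of the $i$-th minimal parabolic subgroup;
- $J_iL_\lambda\cong L_{s_i\lambda}$ when $\lambda_i-\lambda_{i+1}\in\{0,-1\}$.

Indeed, the kernel of $J_i$ is the structure sheaf of a correspondence over the partial flag variety, which gives the first property. This correspondence is the diagonal with a $\mathbb P^1$-bundle over a divisor attached along a section, so $J_i\mathcal O=\mathcal O$. The second property then follows from the relation $\theta_\lambda=J_i\theta_{\lambda-\alpha_i}J_i$ for $\lambda_i-\lambda_{i+1}=1$, where $\theta_\lambda=L_\lambda\otimes-$.

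Call $c\in\mathbb R^k$ *generic* if its entries are distinct modulo $\mathbb Z$. The components of the set of generic points are the *alcoves*. Write $u\preceq v$ if $u$ lies in the convex hull of $S_kv$. This relation is unaffected by adding or deleting a common entry, and it implies $\min u\ge\min v$.

For generic $c$, it is a partial order on $c+\mathbb Z^k$, with finitely many elements below each element. For $v\in c+\mathbb Z^k$, put $L(v)=L_{v-c}$. Let $\mathcal C_{\prec v}$ be the thick subcategory generated by the $L(u)$ with $u\prec v$.

Set $J_i^c=\theta_{-s_i\gamma}J_i\theta_\gamma$, where $\gamma=\lfloor c_i-c_{i+1}\rfloor\epsilon_i$. Use the parameter $c$ in its source and $s_ic$ in its target. Then
$$J_i^cL(v)\cong L(s_iv)\quad\text{if }|v_i-v_{i+1}|<1.\tag{2}$$
For arbitrary $v$, this isomorphism holds modulo the $L(u)$ with $u$ strictly between $v$ and $s_iv$.

To see this, induct on $|v_i-v_{i+1}|$. Let $D$ be the two-dimensional representation of the parabolic with labels $\epsilon_i,\epsilon_{i+1}$. If $v_i-v_{i+1}>1$, apply $J_i^c$ to $D\otimes L(v-\epsilon_i)$, which is filtered by $L(v-\alpha_i)$ and $L(v)$. If $v_i-v_{i+1}<-1$, use $D\otimes L(v-\epsilon_{i+1})$. The same argument applies to the inverse functor. Thus $J_i^c$ identifies $\mathcal C_{\prec v}$ with $\mathcal C_{\prec s_iv}$.

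**Lemma 1.** *There are objects $\nabla(v)$ and $\Delta(v)$, unique up to isomorphism, that are isomorphic to $L(v)$ modulo $\mathcal C_{\prec v}$ and satisfy*
$$\mathrm{RHom}(L(u),\nabla(v))=0=\mathrm{RHom}(\Delta(v),L(u))\qquad(u\prec v).$$
*Write $\nabla^c_\lambda=\nabla(c+\lambda)$ and $\Delta^c_\lambda=\Delta(c+\lambda)$. Then:*

(a) *The vanishing holds whenever $u\not\succeq v$. The complex $\mathrm{RHom}(\Delta(u),\nabla(v))$ is $\mathbb C$ if $u=v$, and is zero otherwise.*

(b) *The objects $\nabla^c_\lambda$ and $\Delta^c_\lambda$ depend only on $\lambda$ and the alcove of $c$. Also $J_i^c\nabla(v)=\nabla(s_iv)$ and $L_d\otimes\nabla^c_\lambda=\nabla^{c-d}_{\lambda+d}$.*

(c) *The object $U^*\otimes\nabla(v)$ is filtered by the $\nabla(v+\epsilon_i)$, $1\le i\le k$, ordered from subobject to quotient by increasing $v_i$.*

*Proof.* Uniqueness holds because the Verdier quotient functor is fully faithful on either orthogonal of $\mathcal C_{\prec v}$.

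By (1), we can take $\nabla(v)=L(v)$ for decreasing $v$, and $\Delta(v)=L(v)$ for increasing $v$. These objects are exceptional and satisfy the stronger vanishing in (a). For general $v$, sort its entries and transport these objects back using the functors $J_i^c$. The sorting and the functors depend only on the alcove. If $\mathrm{RHom}(\Delta(u),\nabla(v))\ne0$, the two vanishing statements give $u\succeq v\succeq u$. This proves (a), and uniqueness gives the rest of (b).

For (c), we may assume by (b) that $v$ is decreasing. Then $U^*\otimes L(v)$ is filtered by the $L(v+\epsilon_i)$ in the stated order. Sorting $v+\epsilon_i$ only exchanges entries that differ by less than $1$. By (2), $L(v+\epsilon_i)=\nabla(v+\epsilon_i)$. ∎

So the $\nabla^c_\lambda$ form an exceptional collection generating $\mathcal C$, with dual collection $\Delta^c_\lambda$. Every $\mathcal F\in\mathcal C$ is filtered by the objects $\mathrm{RHom}(\Delta^c_\lambda,\mathcal F)\otimes\nabla^c_\lambda$.

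Every irreducible $G$-module is a summand of some $(U^*)^{\otimes n}\otimes\det^e$. Hence (c) shows that, for every finite-dimensional $G$-module $M$,
$$\mathrm{RHom}(\Delta^c_\mu,M\otimes\nabla^c_\lambda)\ \text{ is concentrated in degree }0.\tag{3}$$

Let $\mathcal D_c$ consist of the $\mathcal F\in\mathcal C$ for which every $\mathrm{RHom}(\Delta^c_\mu,\mathcal F)$ lies in degrees $\le0$. It is the extension closure of the $\nabla^c_\lambda[n]$ with $n\ge0$. It is stable under $M\otimes-$.

**Lemma 2.** *If $c^+$ and $c^-$ are generic and $c^+-c^-$ is weakly decreasing, then $\mathcal D_{c^-}\subset\mathcal D_{c^+}$.*

*Proof.* After a small translation, the segment from $c^-$ to $c^+$ crosses walls one at a time. So assume that $c^\pm$ lie on the two sides of a single wall $c_i-c_j\in\mathbb Z$, near a general point $c^0$ of that wall. Here $i<j$, and $c_i-c_j$ is larger on the $+$ side. For $v\in c^0+\mathbb Z^k$, write $\nabla^\pm(v)=\nabla^{c^\pm}_{v-c^0}$, and similarly for $\Delta^\pm$.

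Suppose $\mathrm{RHom}(\Delta^+(u),\nabla^-(v))\ne0$. Apply the two vanishing statements of Lemma 1(a) and let $c^\pm\to c^0$. This gives $u\succeq v\succeq u$, so $u\in\{v,(ij)v\}$.

We prove $\nabla^-(v)\in\mathcal D_{c^+}$ by induction on the integer $v_j-v_i$.

If $v_i\ge v_j$, sort $v$ without exchanging these two entries. The functors used are the same on both sides of the wall. They carry $\nabla^+(v)$ and $\nabla^-(v)$ to the same line bundle; when $v_i=v_j$ this uses (2). Thus $\nabla^-(v)=\nabla^+(v)$.

If $v_i<v_j$, put $w=v-\epsilon_j$. By induction, $U^*\otimes\nabla^-(w)\in\mathcal D_{c^+}$. Apply $\mathrm{RHom}(\Delta^+(u),-)$, for $u\in\{v,(ij)v\}$, to the filtration of Lemma 1(c). Only $\nabla^-(v)$ contributes, unless $v_j-v_i=1$. In that case $\nabla^-(w+\epsilon_i)$ may also contribute, but it lies in $\mathcal D_{c^+}$ and comes earlier in the filtration. In both cases $\mathrm{RHom}(\Delta^+(u),\nabla^-(v))$ is the cone of a map between complexes in degrees $\le0$. ∎

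Let $p,p':\mathcal S_k\to\mathcal S_{k-1}$ delete the first, respectively the last, row and column.

**Lemma 3.** *Let $c\in(0,1)^{k-1}$ and $z<1$, with $(z,c)$ generic. For $a\in\mathbb N^{k-1}$,*
$$p^*\Delta^c_a=\Delta^{(z,c)}_{(0,a)},\qquad p'^*\nabla^c_a=\nabla^{(c,z)}_{(a,0)}.$$

*Proof.* Put $v=c+a$. The object $p^*\Delta(v)$ is isomorphic to $L(z,v)$ modulo lower terms. If $u\prec(z,v)$, then $u_1\ge\min(z,v)>z-1$. So $u=(z+e,u')$ with $e\in\mathbb N$, and
$$\mathrm{RHom}(p^*\Delta(v),L(u))=\mathrm{RHom}(\Delta(v),L(u')\otimes Rp_*L_{e\epsilon_1}).$$
The coordinates and cochains belonging to the first row all have first label coordinate $+1$. Hence $Rp_*L_{e\epsilon_1}$ is zero for $e>0$, and is $\mathcal O$ for $e=0$. In the latter case $u'\prec v$. So the complex vanishes, and Lemma 1 gives the first formula. The second is proved in the same way, using the last column. ∎

## 3. The Cauchy filtration

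Let $\mathcal K$ be the Koszul complex of the map
$$\mathfrak n\times\mathfrak n\times\mathfrak b\to\mathfrak n,\qquad (X,X',Y)\mapsto XY-YX'.$$
With $B\times B$ acting by $Y\mapsto bYb'^{-1}$, it is a complex on $\mathcal S\times\mathcal S$. It has even generators $Y_{ab}$ for $a\le b$ and odd generators $\eta_{ab}$ for $a<b$, both of label $(\epsilon_a,-\epsilon_b)$. Let $\mathcal K_n$ be its part of degree $n$ in these generators. We call this the $Y$-degree.

**Proposition 4.** *The functor $\Phi(\mathcal F)=R\mathrm{pr}_{1*}(\mathcal K\otimes\mathrm{pr}_2^*\mathcal F)$ is the identity on the subcategory generated by the $L_a$, $a\in\mathbb N^k$. For generic $c\in(0,1)^k$, the complex $\mathcal K_n$ is filtered by the objects*
$$\nabla^c_a\boxtimes(\Delta^c_a)^\vee,\qquad a\in\mathbb N^k,\ |a|=n,$$
*each occurring once.*

*Proof.* Let $\mathcal K^i$ be obtained from $\mathcal K$ by inverting $Y_{11},\dots,Y_{ii}$. Then $\mathcal K^k$ resolves the functions on $\{Y\in B,\ X=YX'Y^{-1}\}$. It is therefore the kernel of the identity functor. For the first claim, it suffices to show that the kernel $\mathcal K^i/\mathcal K^{i-1}$ kills $L_\lambda$ for $\lambda\in\mathbb N^k$.

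Compute the pushforward by Chevalley–Eilenberg cochains $\zeta_{ab}$ for the second copy of $B$. Filter by the total degree in all generators other than the $Y_{aa}$. This filtration is finite in each weight of the diagonal copy of $T$. The associated graded differential is
$$d\eta_{ab}=X_{ab}Y_{bb}-Y_{aa}X'_{ab},\qquad dY_{ab}=\pm Y_{aa}\zeta_{ab}\qquad(a<b).$$
For $a<i$, the element $Y_{aa}$ is invertible. So the generators $\eta_{ab},X'_{ab},Y_{ab},\zeta_{ab}$ with $a<i$ and $b>a$ can be deleted without changing the cohomology.

Now consider the $i$-th label coordinate for the second torus. It is nonnegative on $L_\lambda$ and on all remaining off-diagonal generators, and is zero on $Y_{aa}$ for $a\ne i$. Every monomial contains a negative power of $Y_{ii}$, which contributes positively. So there are no torus invariants, and the first claim follows.

The set $\{c+a: a\in\mathbb N^k,\ |a|=n\}$ is closed downwards under $\preceq$. Hence $\mathcal K_n$ lies in the category generated by the exceptional collection $\nabla_a\boxtimes\Delta_b^\vee$, with $a,b\in\mathbb N^k$ of size $n$. The dual collection is $\Delta_a\boxtimes\nabla_b^\vee$. The multiplicity complexes are therefore
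$$\mathrm{RHom}(\Delta_a\boxtimes\nabla_b^\vee,\mathcal K_n)=\mathrm{RHom}(\Delta_a,\Phi\nabla_b)=\mathrm{RHom}(\Delta_a,\nabla_b).$$
Now apply Lemma 1(a). ∎

Fix $j$, and let a hat denote deletion of the $j$-th entry. Inserting a zero $j$-th row and column gives a map $\mathcal S_{k-1}\times B\mathbb G_m\to\mathcal S_k$. Let $\mathrm{res}$ be pullback along this map, followed by $\mathbb G_m$-invariants. It commutes with duals. It sends $L_\lambda$ to $L_{\hat\lambda}$ if $\lambda_j=0$, and to zero otherwise.

**Lemma 5.** *Let $c\in(0,1)^k$ be generic with smallest entry $c_j$, and let $a\in\mathbb N^k$. Then $\mathrm{res}\,\Delta^c_a$ is $\Delta^{\hat c}_{\hat a}$ if $a_j=0$, and is zero otherwise.*

*Proof.* If $a_j>0$, every $u\preceq c+a$ has $u_j\ge\min(c+a)>c_j$. So $\mathrm{res}$ kills $\Delta_a$ and $\nabla_a$. If $a_j=0$, their images are isomorphic to $L_{\hat a}$ modulo lower terms.

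Fix $b\in\mathbb N^k$ with $b_j=0$, and put $H_a=\mathrm{RHom}(\mathrm{res}\,\Delta_a,\nabla_{\hat b})$. The complex $(\mathrm{res}\times\mathrm{res})\mathcal K$ is the kernel $\mathcal K$ for $k-1$. By both parts of Proposition 4, $\nabla_{\hat b}$ is filtered by the objects $H_a\otimes\mathrm{res}\,\nabla_a$.

Let $c+a$ be maximal with $H_a\ne0$. Applying $\mathrm{RHom}(\Delta_{\hat a},-)$ to this filtration gives $H_a=\mathrm{RHom}(\Delta_{\hat a},\nabla_{\hat b})$, so $a=b$. Hence $H_a=0$ whenever $c+a\succ c+b$. As $b$ varies, this is the orthogonality that characterizes $\Delta_{\hat a}$. ∎

## 4. Vanishing

Let $\mathfrak p\subset\mathfrak g^2$ and $\mathfrak q\subset\mathfrak g$ be $B$-submodules such that the commutator maps $\mathfrak p$ into $\mathfrak q$. Let
$$\mathcal A(\mathfrak p,\mathfrak q)=\mathbb C[\mathfrak p]\otimes\wedge^\bullet\mathfrak q^*$$
be the Koszul algebra of the commutator, placed in degrees $\le0$. Write $\mathbf H=R\mathrm{Ind}_B^G$ for hypercohomology on $G\times_B\mathfrak p$.

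For $1\le j\le k$, put $\mathcal A_j=\mathcal A(\mathfrak n\times\mathfrak b_j,\mathfrak q_j)$, where
$$\mathfrak b_j=\{Y\in\mathfrak b:Y_{ii}=0\text{ for }i\le j\},\qquad \mathfrak q_j=\{Z\in\mathfrak n:Z_{i,i+1}=0\text{ for }i<j\}.$$
In particular, $\mathcal A_k=\mathcal A(\mathfrak n^2,[\mathfrak n,\mathfrak n])$ defines the derived flag commuting scheme familiar from Neguț's work (see [GN]).

We view $\mathcal A_j$ as a complex on $\mathcal S$ through $X$. For a finite-dimensional $G$-module $M$,
$$(\mathbf H(\mathcal A_j\otimes L_d)\otimes M)^G=R\Gamma(\mathcal S,\mathcal A_j\otimes L_d\otimes M).\tag{4}$$

**Lemma 6.** *Let $c_0,\dots,c_k<1$ be distinct modulo $\mathbb Z$. Assume that either $0<c_j=\min(c_1,\dots,c_k)$, or $j=k$ and $c_1,\dots,c_{k-1}>0$. Put $c=(c_1,\dots,c_k)$ and $c^\flat=(c_0,\hat c)$. Then each $Y$-degree of (4) is filtered by complexes*
$$\mathrm{RHom}\big(\Delta^{c^\flat}_{(0,\hat a)},\ M\otimes\nabla^{c-d}_{a+d}\big),\qquad a\in\mathbb N^k,\ a_j=0.$$

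*Proof.* Deleting the zero first column of $Y\in\mathfrak b_j$ gives exactly an upper triangular matrix with its $j$-th column deleted. The equations match in the same way. So $\mathcal A_j$ is the pullback of $(1\times\mathrm{res})\mathcal K$ along $(\mathrm{id},p):\mathcal S_k\to\mathcal S_k\times\mathcal S_{k-1}$.

The first case now follows from Proposition 4 and Lemmas 5 and 3. The second case reduces to the first: by Lemma 3, if $a_k=0$ then $\nabla^c_a$ is independent of $c_k<1$. ∎

**Theorem 7.** *Let $f:[0,k]\to\mathbb R$ be concave. Choose integers $h_i\le\lceil f(i)\rceil$ for $0\le i\le k$, with equality for $0<i<k$. Put $d_i=h_i-h_{i-1}$. Then $\mathbf H^n(\mathcal A_k\otimes L_d)=0$ for $n>0$. If $f$ is affine, this holds for all $n\ne0$.*

*Proof.* Subtract from $f$ a small generic positive affine function. The ceilings do not change, and the numbers $c_i=h_i-f(i)$ now satisfy the hypotheses of Lemma 6 with $j=k$. Moreover
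$$c^\flat-(c-d)=\big(f(i)-f(i-1)\big)_{i=1}^k.$$
This vector is weakly decreasing, so Lemma 2 gives the first claim. If $f$ is affine, the vector is constant. Then $c^\flat$ and $c-d$ lie in the same alcove, and (3) applies. ∎

**Proposition 8.** *The complex $\mathbf H(\mathcal A_1)$ is concentrated in degree $0$. For $2\le j\le k$, the complex $\mathbf H(\mathcal A_j\otimes L_{\alpha_{j-1}})$ lies in degrees $\le0$.*

*Proof.* For the first claim, take $j=1$, $d=0$ and $c_0$ close to $c_1$ in Lemma 6, and apply (3).

For the second, fix distinct $c_{j+1},\dots,c_k\in(\frac13,\frac23)$. For small $\varepsilon>0$, put
$$c_j=\varepsilon,\qquad c_{j-1}=1-\varepsilon,\qquad c_i=(3(j-1-i)-1)\varepsilon\quad(0\le i\le j-2).$$
Lemma 6 applies with $d=\alpha_{j-1}$, and
$$c^\flat-(c-d)=\varepsilon\,(3,\dots,3,-2,0,\dots,0),$$
with $-2$ in position $j$. Subtracting $2\varepsilon$ from the last $k-j$ entries of $c^\flat$ does not change its alcove, and makes this vector weakly decreasing. Apply Lemma 2. ∎

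## 5. Proof of Theorem A

Let $P=\mathbb C[\mathfrak g^2]$ and $R=\mathbb C[\mathfrak t^2]$. The ring $R$ acts on our Koszul algebras through the diagonal entries $x_i,y_i$.

The map $G\times_B\mathfrak p\to\mathfrak g^2$ is proper. So for $\mathcal A=\mathcal A(\mathfrak p,\mathfrak q)$, the cohomology of $\mathbf H(\mathcal A)$ is finite over $P$. Grothendieck duality gives
$$\mathrm{RHom}_P(\mathbf H(\mathcal A),P)\cong\mathbf H(\mathcal A\otimes\omega)[e-2k^2],\tag{5}$$
where
$$e=\dim\mathfrak n+\dim\mathfrak p-\dim\mathfrak q,\qquad\omega=\det\mathfrak n\otimes\det\mathfrak p^*\otimes\det\mathfrak q.$$
Hence, if $\mathbf H(\mathcal A)$ and $\mathbf H(\mathcal A\otimes\omega)$ are both concentrated in degree $0$, then $\mathbf H^0(\mathcal A)$ is Cohen–Macaulay of pure dimension $e$.

Steps 1 and 2 below give the type A results that we need from [Gi] and [SY]. We include short proofs.

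**Step 1. The algebra $K=\mathbf H^0(\mathcal A(\mathfrak b^2,\mathfrak n))$ is the normalization of $\mathbb C[\mathfrak X]$.**

The quotient of $\mathcal A(\mathfrak b^2,\mathfrak n)$ by the termwise regular sequence $x_1,\dots,x_k,y_1$ is $\mathcal A_1$. By Proposition 8 and the graded Nakayama lemma, $\mathbf H(\mathcal A(\mathfrak b^2,\mathfrak n))$ is concentrated in degree $0$. Here $\omega$ is trivial, so $K$ is Cohen–Macaulay of dimension $k^2+k$.

Where $X$ is regular, the map $G\times_B\mathfrak b^2\to\mathfrak g^2$ is finite. There $\operatorname{Spec}K$ is the ordinary scheme of commuting pairs with a stable flag. It is a vector bundle, with fibre the centralizer $\mathbb C[X]$, over the smooth irreducible variety of regular $X$ with a stable flag. The same holds where $Y$ is regular.

The remaining locus has codimension at least $2$. Indeed, the commuting pairs in which $X$ has $\ell$ distinct eigenvalues form a set of dimension $k^2+\ell$. For $\ell=k-1$, each component contains a pair with $X$ or $Y$ regular.

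By Serre's criterion, $K$ is a normal domain. It is finite and birational over $\mathbb C[\mathfrak X]$, which proves the claim. In particular, $S_k$ acts on $K$ by $P$-algebra automorphisms.

**Step 2. We have $K^{S_k}=\mathbb C[C]$.**

Let $\mathcal Z=P\otimes\wedge^\bullet\mathfrak g^*$ be the Koszul complex of $C$, and let $\mathcal Z'=\mathbf H(\mathcal A(\mathfrak b^2,\mathfrak b))$. The latter is filtered by the $K\otimes\wedge^i\mathfrak t^*[i]$, so $H^0(\mathcal Z')=K$.

Both complexes are self-dual over $P$, with cohomological shift $k^2$ and grading twist $2k^2$. The transpose of the restriction map $\mathcal Z\to\mathcal Z'$ therefore induces a $P$-linear $G$-map $\tau:K\to\mathbb C[C]$ of degree $0$. Where $X$ is regular semisimple, restriction is étale locally the diagonal $\mathcal Z\to\mathcal Z^{\oplus k!}$. So $\tau$ is generically nonzero.

Generically, then, $\tau(g)=\operatorname{Tr}(\psi g)$ for a nonzero $G$-invariant rational function $\psi$ of degree $0$ on $\mathfrak X$. Such a function comes from $\mathfrak t^2$. It is regular where the $x_i$ are distinct, and also where the $y_i$ are distinct, because $K$ is étale over $C$ there. The rest of $\mathfrak t^2$ has codimension $2$, so $\psi$ is constant.

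Thus $\tau(1)$ is a nonzero constant, and $\mathbb C[C]$ is a direct summand of the normal domain $K$. It is therefore a normal domain, and so equals $K^{S_k}$.

**Step 3. The algebra $\bar K=K/R_+K$ is isomorphic to $\mathbf H^0(\mathcal A_k)$.**

By Step 1, $\mathbf H^0(\mathcal A_1)=K/(x_1,\dots,x_k,y_1)$. In $\mathcal A_j/y_{j+1}$, the equation $[X,Y]_{j,j+1}$ vanishes identically. Its Koszul generator spans a $B$-stable line of label $\alpha_j$. This gives an exact sequence
$$0\to\mathcal A_{j+1}\otimes L_{\alpha_j}[1]\to\mathcal A_j/y_{j+1}\to\mathcal A_{j+1}\to0.$$
By Proposition 8, $\mathbf H$ of the first term lies in degrees $\le-1$. By induction on $j$, each $\mathbf H(\mathcal A_j)$ lies in degrees $\le0$, and
$$\mathbf H^0(\mathcal A_{j+1})=\mathbf H^0(\mathcal A_j)/y_{j+1}.$$
This proves the claim.

**Step 4. The algebra $\bar K$ is a Cohen–Macaulay domain, birational to $\mathcal N$.**

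For $\mathcal A_k$ we have $e=k^2-1$ and $\omega=L_{\epsilon_1-\epsilon_k}$. Apply Theorem 7 twice: with $f=0$ and $h=0$, and with $f=\frac12$ and $h=(0,1,\dots,1,0)$. By (5), $\bar K$ is Cohen–Macaulay of dimension $k^2-1$.

It is supported on $\mathcal N$. The pairs in which $X$ has $\ell$ Jordan blocks form a subset of dimension $k^2-\ell$. So $\bar K$ embeds in its restriction to the locus where $X$ is regular. On that locus the stable flag is unique, and $\operatorname{ad}X:\mathfrak n\to[\mathfrak n,\mathfrak n]$ is surjective with kernel $X\mathbb C[X]$. Hence $\operatorname{Spec}\bar K$ coincides there with the reduced irreducible variety $\mathcal N$.

**Step 5. Conclusion.**

By Step 4, every $P$-algebra automorphism of $\bar K$ is trivial. So $S_k$ acts trivially on $\bar K$, and the map $\mathbb C[C]=K^{S_k}\to\bar K$ is surjective. Therefore $\bar K=\mathbb C[\mathcal N]$, and $\mathcal N$ is Cohen–Macaulay.

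By the graded Nakayama lemma, $K=R\cdot\mathbb C[C]=\mathbb C[\mathfrak X]$. So $\mathfrak X$ is normal. The duality (5), taken over $\mathfrak g^2\times\mathfrak t^2$, identifies the canonical module of $K$ with $K$. This proves part 3.

Averaging over $S_k$ shows that the kernel of $\mathbb C[C]\to\bar K$ is
$$(R_+\cdot\mathbb C[C])^{S_k}=R_+^{S_k}\cdot\mathbb C[C].$$
By Weyl's theorem, the ideal $R_+^{S_k}$ is generated by the sums $\sum_i x_i^ay_i^b=\operatorname{tr}X^aY^b$. This proves part 1.

Finally, $\mathbb C[\mathcal N]=\mathbf H(\mathcal A_k)$ has no other cohomology, so its character is an Euler characteristic. The Weyl character formula gives the expression in part 2. That expression is invariant under $z_i\mapsto z_{k+1-i}^{-1}$, so the sign in our labels does not matter.

In $K_0(\mathcal S)$, the part of $\mathcal A_k$ of $Y$-degree $n$ has class $\sum[L_\beta]$, summed over $\beta\in Q_+$ of height $n$. Since $\chi(\mathcal S,L_\beta\otimes M)=\dim M(\beta)$, the multiplicity formula follows. ∎

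## 6. Weyl modules as covariants

The next result holds in any number of variables. Its proof is modelled on the trace calculus of Procesi [Pr] and Razmyslov.

Let $A=\mathbb C\oplus A_+$ be any finitely generated commutative augmented algebra. Let $\mathcal O$ be the coordinate ring of the scheme of algebra homomorphisms $\rho:A\to\operatorname{End}U$. Put $\Lambda=\wedge^{km}(V\otimes U)$.

For $\xi\in\mathfrak g$, let $F_{pq}(\xi)$ be the derivation of the exterior algebra induced by $E_{pq}\otimes\xi$. The current $E_{pq}(a)=E_{pq}\otimes a$ acts on $\mathcal O\otimes\Lambda$ by $F_{pq}(\rho(a))$. A generator $v$ of $\wedge^{km}(\mathbb C^m\otimes U)$ is a highest weight vector. This gives a map
$$\varphi:\mathbb W(k\omega_m)\to(\mathcal O\otimes\Lambda)^{SL(U)}.$$

**Proposition 9.** *The map $\varphi$ is an isomorphism.*

*Proof.* Enlarge $V$ to $V'$ by adding $l$ basis vectors at the beginning, indexed by letters $i$, and $l$ at the end, indexed by letters $j$. Let $\mathbb W'$ and $\Lambda'$ be the corresponding spaces for the weight $k\omega_{m+l}$. Their weights, normalized to have sum $k(m+l)$, have all coordinates in $[0,k]$.

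Call a weight vector *inner* if its $i$-coordinates are all $k$ and its $j$-coordinates are all $0$. The inner part of $\Lambda'$ is $\Lambda$. We claim that the inner part of $\mathbb W'$ is $\mathbb W=\mathbb W(k\omega_m)$.

Each of the two Weyl modules is a quotient of an induced module $\mathcal U(\mathfrak n_-\otimes A)\otimes\operatorname{Sym}(h\otimes A_+)$. Here $h$ is the simple coroot on which the highest weight $\lambda$ is nonzero, and the currents of the other simple coroots kill the generator. The kernel is $\sum_s\mathcal U(\mathfrak n_-\otimes A)N_s$, where $N_s$ is generated under $e_s\otimes A$ by the weight spaces $\lambda-n\alpha_s$ with $n>\lambda(h_s)$. For a newly added node $s$, the space $N_s$ has no component of weight $\lambda$, so it contributes no inner vectors. The inner parts of the induced module and of its kernel are therefore those for $V$. This proves the claim.

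*Construction of the inverse.* By skew Howe duality, $(\Lambda')^{SL(U)}$ is the irreducible $\mathfrak{sl}(V')$-module of highest weight $k\omega_{m+l}$. Identify it with $\mathcal U(\mathfrak{sl}(V'))v\subset\mathbb W'$. Let $\pi:\Lambda'\to\mathbb W'$ be averaging over $SL(U)$, followed by this inclusion.

The ring $\mathcal O$ is generated by the bilinear symbols $[a,\xi]=\operatorname{tr}(\xi\rho(a))$, for $a\in A_+$ and $\xi\in\mathfrak g$. With $e_{st}$ the matrix units of $\mathfrak g$, the relations are
$$\sum_{s,t}[a,e_{st}\xi]\,[b,e_{ts}]=[ab,\xi].\tag{6}$$
For $w\in\Lambda$, choose $l\ge n+2$ and distinct auxiliary indices, and set
$$\Psi\big([a_1,\xi_1]\cdots[a_n,\xi_n]\otimes w\big)=\prod_tE_{i_tj_t}(a_t)\cdot\pi\Big(\prod_tF_{j_ti_t}(\xi_t)\,w\Big).$$
This vector is inner, so it lies in $\mathbb W$. It does not change when $l$ grows. It does not depend on the choice of indices, because even permutations of the $i$'s and of the $j$'s fix inner vectors. In particular, it is symmetric in the $n$ symbols.

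*The relations.* Writing the $F$'s in terms of anticommuting wedge and contraction operators gives
$$\sum_{s,t}F_{j_1i_1}(e_{st}\xi)F_{j_2i_2}(e_{ts})=-E_{j_1i_2}F_{j_2i_1}(\xi).$$
Suppose $u\in\mathbb W'$ has $i_2$-coordinate $k$ and $j_1$-coordinate $0$. Then $E_{i_2j_2}(b)u=E_{i_1j_1}(a)u=0$ by the bound on weights, so
$$-E_{i_1j_1}(a)E_{i_2j_2}(b)E_{j_1i_2}u=E_{i_1j_1}(a)E_{j_1j_2}(b)u=E_{i_1j_2}(ab)u.$$
These two identities show that $\Psi$ respects the ideal generated by (6). Since $\Psi$ is $SL(U)$-invariant, it factors through the averaging map $\mathcal O\otimes\Lambda\to(\mathcal O\otimes\Lambda)^{SL(U)}$.

*Injectivity.* If $w$ has $i$-coordinate $k$ and $j$-coordinate $0$, then $F_{ij}(\rho(a))F_{ji}(\xi)w=[a,\xi]\,w$. Applying the analogue of $\varphi$ for $V'$ to the definition of $\Psi$ therefore gives $\varphi\Psi=\mathrm{id}$ on invariants.

*Surjectivity.* The image of $\Psi$ is spanned by the inner vectors $\prod_tE_{i_tj_t}(a_t)u$, where the indices are distinct and $u\in\pi(\Lambda')$ is a weight vector. It contains $v$ and is stable under $\mathfrak{sl}(V)$. For indices $p\ne q$ of $V$ and unused auxiliary indices $i,j$, the bound on weights gives
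$$E_{pq}(a)u=-E_{ij}(a)E_{jq}E_{pi}u.$$
So the image is stable under all currents, and $\Psi$ is surjective. ∎

**Proof of Theorem B.** Take $A=\mathbb C[x,y]$, so that $\mathcal O=\mathbb C[C]$. Under Proposition 9, the map in (G) is restriction of covariants to diagonal pairs. It is injective because $C$ is reduced and the diagonalizable pairs are dense.

The current $h_m\otimes a$ multiplies $v$ by $\operatorname{tr}\rho(a)$. So passing to the local Weyl module divides $\mathbb C[C]$ by the traces of positive degree. By Theorem A(1),
$$W(k\omega_m)=(\mathbb C[\mathcal N]\otimes\Lambda)^{SL(U)}.$$
Apply Theorem A(2) to each $G$-isotypic component of $\Lambda\otimes\det^{-m}$. We obtain an isomorphism of $\mathfrak{sl}(V)$-modules
$$W(k\omega_m)\cong\bigoplus_{a\in(m^k)+Q_+}\Lambda(a),\qquad\Lambda(a)=\bigotimes_i\wedge^{a_i}V.$$
This is (L).

The dimension counts nonnegative walks of length $k$ from $0$ to $0$, where a step $a-m$ has weight $\binom ra$. The unrestricted walks of length $j$ from $0$ to $0$ have total weight $\binom{rj}{mj}$. The generating function follows from Spitzer's identity [Sp]. ∎

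For example, the modules $W(k\omega_2)$ for $\mathfrak{sl}_4$ have dimensions $6,53,554,\dots$.

## 7. Proof of Theorem C

We use the fact that the commuting varieties of $\mathfrak n$ and $\mathfrak b$ can have components of excess dimension (compare [GR]).

Let $\lambda,\mu$ be as in §1. Skew Howe duality gives
$$\Lambda=\wedge^{|\mu|}(V\otimes U)=\bigoplus_\nu V_{\nu'}\otimes U_\nu,$$
summed over partitions $\nu$ of $|\mu|$ in the $k\times r$ box. Let $w$ be the joint highest weight vector of the summand $\nu=\mu$.

Let $Z\subset\mathfrak b^2$ be a closed, reduced, $B$-stable cone of commuting pairs. Let $M_Z\subset\mathbb C[Z]\otimes\Lambda$ be the $\mathfrak{sl}(V)\otimes A$-submodule generated by $w$. It is a quotient of $\mathbb W(\lambda)$. If $Z\subset\mathfrak n^2$, it is a quotient of $W(\lambda)$.

Let $\Gamma_Z(\mu)$ be the image of $P\otimes U_\mu^*$ in $H^0(G\times_BZ,L_\mu)$. We claim that, compatibly with restriction in $Z$,
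$$M_Z\cong\bigoplus_\nu V_{\nu'}\otimes(\Gamma_Z(\mu)\otimes U_\nu)^G.\tag{7}$$

By the first fundamental theorem [Pr], $(\mathbb C[C]\otimes\operatorname{End}U^{\otimes|\mu|})^G$ is generated by traces, permutations, and the operators $\rho(a)$ on single factors. Tensor with $\operatorname{End}V^{\otimes|\mu|}$ and antisymmetrize; permutations of the $U$'s then become permutations of the $V$'s. It follows that $(\mathbb C[C]\otimes\operatorname{End}\Lambda)^G$ is generated by traces and $\mathfrak{gl}(V)\otimes A$.

On $Z$ we have $E_{11}(a)w=\operatorname{tr}\rho(a)\,w$ and $E_{rr}(a)w=0$. So the traces and the scalar currents already preserve $M_Z$. Thus $M_Z$ consists of all functions $z\mapsto F(z)w$ with $F\in(P\otimes\operatorname{End}\Lambda)^G$. Since $w$ generates a $G$-summand $U_\mu$ of $\Lambda$, this is (7).

Let $\delta=(k-1,\dots,1,0)$, and take $\mu=N\delta+(m^k)$ with $N\ge1$. Changing $m$ only twists $\Gamma_Z(\mu)$ by a power of the determinant. So each isotypic component of $\Gamma_Z(N\delta)$ appears in (7) once $m$, and then $r$, are large enough.

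For irreducible $Z$, the ring $\Gamma_Z=\bigoplus_{N\ge0}\Gamma_Z(N\delta)$ is the homogeneous coordinate ring of $G\times_BZ\subset\mathfrak g^2\times\mathbb P(U_\delta)$. It is a domain of dimension $\binom k2+\dim Z+1$.

**Failure of (L).** Suppose (L) holds for all $r$ and all $\mu$ with $k$ parts. Its right side is a submodule of $\Lambda$, so it contains $V_{\nu'}$ at most $\dim U_\nu$ times.

Let $Z\subset\mathfrak n^2$ be irreducible. By (7), each $U_\nu^*$ occurs in $\bigoplus_{N\ge1}\Gamma_Z(N\delta)$ at most $\dim U_\nu$ times; note that $\nu$ determines $N$. Grade $\Gamma_Z$ by $N$ plus the polynomial degree. In degrees $\le n$, only weights with $|\nu_i|\le kn$ occur. So the part of this nonzero ideal in degrees $\le n$ has dimension at most
$$\sum_{|\nu_i|\le kn}(\dim U_\nu)^2=O(n^{k^2}).$$
Hence $\binom k2+\dim Z+1\le k^2$. For $k=6$ this says $\dim Z\le20$.

Let $\mathfrak u$ be the nilradical of the parabolic subalgebra with blocks $(1,2,2,1)$. Then $\dim\mathfrak u=13$ and $\dim[\mathfrak u,\mathfrak u]=5$. The commuting pairs in $\mathfrak u^2$ therefore have a component $Z$ of dimension at least $26-5=21$. It is a $B$-stable cone, and we have a contradiction.

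**Failure of (G).** Let $k=30$, and let $Z_0$ be the closure of $B\cdot\mathfrak t^2$. Then $\dim Z_0\le435+60=495$. By equivariance, elements of $M_{Z_0}$ are determined by their values on $\mathfrak t^2$. So $M_{Z_0}$ is the image of the map in (G).

The nilradical with blocks $(10,10,10)$ has dimension $300$, and its derived algebra has dimension $100$. So its commuting pairs form a set $Z_1$ of dimension at least $500$. In particular, $Z_1\not\subset Z_0$.

For large $N$, the restriction $\Gamma_{Z_0\cup Z_1}(N\delta)\to\Gamma_{Z_0}(N\delta)$ thus has a nonzero kernel. By (7), so does $M_{Z_0\cup Z_1}\to M_{Z_0}$ for suitable $m$ and $r$. Since $M_{Z_0\cup Z_1}$ is a quotient of $\mathbb W(\lambda)$, the map in (G) is not injective. ∎
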